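\documentclass[11pt]{article}

\usepackage{fullpage,latexsym,amsmath,amsfonts}

\def\01{\{0,1\}}
\newcommand{\ceil}[1]{\lceil{#1}\rceil}
\newcommand{\floor}[1]{\lfloor{#1}\rfloor}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IP}{\mbox{\rm IP}}
\newcommand{\Tab}{\mathrm{Tab}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newenvironment{proof}
{\noindent {\bf Proof. }}
{{\hfill $\Box$}\par\medskip}

\begin{document}

\title{Error-Correcting Data Structures: Trading Probes for Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An error-correcting data structure answers queries about a stored object with few probes,
even after an adversary has flipped some of the stored bits.
How short it can be depends on how short locally decodable codes can be.
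Ball, Podolskii, and Prior recently encoded $n$ bits in a 3-probe code of length
$\exp((\log n)^{O(\log\log n)})$, and asked whether more probes can improve on this.
We show that they can. For every $p\geq 13$, constant or not, we construct a binary linear
$p$-probe code of length
$$
\exp\left((\log n)^{O(1+(\log\log n)/p)}\right),
$$
whose decoder errs with probability at most $p\delta+1/n^2$ at noise rate $\delta$.
This gives shorter error-correcting data structures for {\sc Membership} and {\sc Inner product}.
The proof rests on two ways of lowering the degree of a polynomial over $\F_2$ at the price of one or two probes.
\end{abstract}

\section{Introduction}

Suppose we store some data and later answer questions about it by reading a few stored bits.
If the memory may be corrupted, how much longer does the stored string have to be?
De Wolf~\cite{wolf} made this question precise as follows.

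\begin{definition}
Consider a data structure problem $F:D\times Q\rightarrow A$, with data items $D$, queries $Q$, and answers $A$.
A map $\phi:D\rightarrow\01^N$ is a \emph{$(p,\delta,\eps)$-error-correcting data structure} for $F$ of length $N$
if some randomized decoder does the following. Given any $q\in Q$ and access to any string within Hamming distance
$\delta N$ of some $\phi(x)$, it reads at most $p$ bits and outputs $F(x,q)$ with probability at least $1-\eps$.
\end{definition}

Two problems are at the center of~\cite{wolf}:
\begin{itemize}
\item {\sc Membership.} The data is an $x\in\01^n$ of weight at most $s$, and query $i\in[n]$ asks for $x_i$.
\item {\sc Inner product ($\IP_{n,r}$).} The data is any $x\in\01^n$, and a query $y\in\01^n$
of weight at most $r$ asks for $x\cdot y$ mod 2.
\end{itemize}
The case $s=n$ of the first problem has its own name, due to Katz and Trevisan~\cite{kt}.

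\begin{definition}
A \emph{$(p,\delta,\eps)$-locally decodable code} (LDC) for $n$ bits is a $(p,\delta,\eps)$-error-correcting
data structure for {\sc Membership} with $s=n$. It is \emph{linear} if $\phi$ is linear over $\F_2$.
\end{definition}

This case is the bottleneck for the whole model. Any data structure can be protected by encoding it with an LDC,
and de Wolf showed that the optimal length for {\sc Membership} lies between that of an LDC for $s$ bits and
$O(\log n)$ times that of an LDC for $O(s)$ bits, up to changes in $\delta$ and $\eps$.
So we would like to know how the length of LDCs decreases as the number of probes grows.

For many years the best answer for small $p$ came from matching vector codes~\cite{yekhanin,efremenko,dgy},
which get shorter as $p$ increases. Then Ball, Podolskii, and Prior~\cite{bpp} found a 3-probe code that is shorter than
the known matching vector codes for every constant $p$. Their bound does not depend on $p$, and they ask whether
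additional probes can be put to use~\cite[Section~1.4]{bpp}.

\paragraph{Comment on terminology.}
As in~\cite{wolf}, a ``query'' is a question about the data and a ``probe'' reads one stored bit.
All our codes are binary. We write $\log$ for the binary logarithm, $\Delta(\cdot,\cdot)$ for Hamming distance,
$u_S$ for the monomial $\prod_{\ell\in S}u_\ell$, and $[{\cal E}]$ for the indicator of a statement $\cal E$.
Distance between distributions is total variation distance.

\subsection{Our results}

\subsubsection{Locally decodable codes}

Our main result answers the question of~\cite{bpp}.

\begin{theorem}\label{thmain}
There is a constant $C$ such that for all sufficiently large $n$ and all $p\geq 13$, there is a linear code for $n$ bits of length
$$
N\leq\exp\left((\log n)^{C(1+(\log\log n)/p)}\right)
$$
that is a $(p,\delta,p\delta+1/n^2)$-LDC for every $\delta$.
The decoder is non-adaptive, outputs the parity of the bits it reads, and is always correct on an uncorrupted codeword.
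\end{theorem}

Here is how this compares with earlier constructions. The first two rows are for constant $p$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c|c}
Construction & probes & $\log N$ & linear\\ \hline
Low-degree polynomials~\cite{bik} & $p$ & $O(n^{1/(p-1)})$ & yes\\
Matching vectors~\cite{efremenko} & $p=2^k$ & $\exp((\log n)^{1/k+o(1)})$ & yes\\
Ball et al.~\cite{bpp} & 3 & $(\log n)^{O(\log\log n)}$ & no\\
Ball et al.~\cite{bpp} & 3 & $(\log n)^{O((\log\log n)^2)}$ & yes\\
Theorem~\ref{thmain} & $p\geq 13$ & $(\log n)^{O(1+(\log\log n)/p)}$ & yes
\end{tabular}
\end{center}

For every $c>0$, a constant number of probes thus suffices for $\log N\leq(\log n)^{c\log\log n}$.
If $p$ tends to infinity, however slowly, the exponent is $o(\log\log n)$, and it keeps falling until the length
becomes quasipolynomial at $p=\Theta(\log\log n)$.
Among linear codes, already $p=13$ replaces the exponent $(\log\log n)^2$ by $\log\log n$.

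The theorem falls short of what one would most like to know, namely whether constantly many probes are compatible
with polynomial length. It says nothing about $p\leq 12$, and for growing $p$ it tolerates a noise rate of order
$1/p$ rather than a constant one.

\subsubsection{{\sc Membership} and {\sc Inner product}}

In Section~\ref{secapps} we carry the tradeoff over to other problems.
With $p\geq 13$ probes we get length
$$
\exp\left((\log s)^{O(1+(\log\log s)/p)}\right)\log n
\mbox{ \ \ and \ \ }
\exp\left(r(\log n)^{O(1+(\log\log n)/p)}\right)
$$
for {\sc Membership} and $\IP_{n,r}$, respectively. For $\IP_{n,r}$, de Wolf proved an upper bound of
$p\cdot 2^{r(p-1)^2n^{1/(p-1)}}$, and a lower bound of $\Omega((n/r)^{r/p})$ that holds even without noise.

\subsection{Related work}

\paragraph{Other bounds.}
Two-probe LDCs need exponential length~\cite{kw}, and 3-probe LDCs need nearly cubic length~\cite{agkm}.
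Gupte and Ragavan~\cite{gr} improved the dependence of matching vector constructions on $p$. They get
$\log N=\exp((\log n)^{1/p+o(1)})$ over a large alphabet, unconditionally for $p\leq 15$ and under a
number-theoretic conjecture for every constant $p$.
Much shorter structures exist if the decoder may give up on some queries~\cite{cgw}; we do not allow that.

\paragraph{What we take from Ball, Podolskii, and Prior.}
The architecture of Section~\ref{sechigh} is theirs. They view the data as a polynomial and lower its degree by a
constant factor per stage. A stage reveals masked products of public bits and hidden bits, and its masks become hidden
bits of the next stage. It is also their idea, building on Sherstov~\cite{sherstov}, to use a modular linear form whose
fibers look alike to low-degree polynomials.

Their efficient stage works over a prime field with more than $\log n$ elements, and their stage over $\F_2$ is more costly.
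Since we want to add up $p$ symbols using $p$ bit-probes, we need an efficient stage over $\F_2$.
Ours sums over all candidates for the hidden bits, and tests each candidate's distance from the truth modulo many small primes.
The fibers are then analyzed by a short combinatorial argument (Lemma~\ref{lemfiber}).
The other two ingredients are the chaining of reductions in Section~\ref{secchain}, which is simple,
and a different reduction for low degrees in Section~\ref{seclow}.

\paragraph{Other borrowed ideas.}
Testing a Hamming distance modulo several primes goes back to~\cite{bbr} and underlies matching vector codes.
Section~\ref{seclow} expands a product of additive shares and distributes the monomials, as in~\cite{bik}.
Its list-decoding lemma is a variant of the argument of Zyablov and Pinsker~\cite{zp}.

\section{The code}\label{seccode}

Let $m=\ceil{\log n}$, which we assume is large. After padding with zeroes, the data is a function $f:\01^m\rightarrow\F_2$,
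and query $i\in\01^m$ asks for $f(i)$. The degree of such a function is that of its multilinear polynomial.
Let $P_d$ be the space of functions of degree at most $d$, so that $f\in P_m$.

\subsection{Chaining degree reductions}\label{secchain}

A reduction spends a few probes to replace the question ``what is $f(i)$?''\ by the same question about a
polynomial of lower degree.

\begin{definition}\label{defred}
A \emph{$c$-probe reduction from degree $d$ to degree $d'$}, of \emph{size} $M$ and \emph{bias} $\eta$, consists of
\begin{itemize}
\item sets $R,X_1,\ldots,X_c$, each with at most $2^M$ elements, and address maps $\tau_j:\01^m\times R\rightarrow X_j$;
\item for each $f\in P_d$, tables $\Tab^f_j:X_j\rightarrow\F_2$ and polynomials $f_\rho\in P_{d'}$ (one for each $\rho\in R$),
all depending linearly on $f$.
\end{itemize}
We require that for all $f$, $i$, and $\rho$,
$$
f(i)=f_\rho(i)+\sum_{j=1}^c\Tab^f_j(\tau_j(i,\rho)),
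$$
and that for all $i$ and $j$, if $\rho$ is uniform then $\tau_j(i,\rho)$ is within distance $\eta$ of uniform on $X_j$.
\end{definition}

The polynomial $f_\rho$ depends on $\rho$ but not on $i$. Hence later addresses may contain $\rho$
and still be nearly uniform.

\begin{lemma}\label{lemchain}
Suppose a sequence of reductions leads from degree $m$ to degree 0. Suppose each has size at most $M$ and uses at least one probe,
and that they use $p-1$ probes in total. Let $\eta$ be the sum of the biases of these probes.
Then there is a linear code consisting of $p$ tables of equal length, at most $2^{2pM}$ each,
such that $f(i)$ is always the parity of one randomly chosen probe per table.
The distances of these $p$ probes from uniform sum to at most $\eta$.
In particular, the code is a $(p,\delta,p\delta+\eta)$-LDC.
\end{lemma}

\begin{proof}
Say there are $k$ reductions, with randomness from $R_1,\ldots,R_k$. Write $f_{\rho_1\ldots\rho_e}$ for the polynomial that
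results from the first $e$ of them. For the $j$th probe of the $e$th reduction we store a table indexed by
$(\rho_1,\ldots,\rho_{e-1},\tau)$, whose entry is $\Tab_j^{f_{\rho_1\ldots\rho_{e-1}}}(\tau)$.
One more table, indexed by $(\rho_1,\ldots,\rho_k)$, holds the constants $f_{\rho_1\ldots\rho_k}$.
Each index set is a product of some of the at most $2p$ sets that occur in the reductions.
We repeat each table until its length is the product of the sizes of all these sets.

The decoder picks independent uniform $\rho_1,\ldots,\rho_k$, and in each table probes a random copy of the corresponding entry.
The identities of Definition~\ref{defred} telescope, so the parity is $f(i)$.
Since $\rho_e$ is independent of $\rho_1,\ldots,\rho_{e-1}$, each probe is as close to uniform as it was in its own reduction,
and the last probe is exactly uniform. If a $\delta_j$-fraction of the $j$th table is corrupted, then $\sum_j\delta_j\leq p\delta$.
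The probability of reading some corrupted bit is at most $\sum_j\delta_j+\eta$.
\end{proof}

\subsection{High degree: 1 probe}\label{sechigh}

Here we show that a single probe can lower the degree by a factor $2^{\Omega(t)}$ at size $m^{O(t)}$,
as long as the degree exceeds a threshold of order $\log^4m$.

\paragraph{Fibers of a linear form.}
Let $\pi$ be an odd prime. Consider vectors $v$ with $2\pi$ coordinates $v_{b,1},v_{b,2}$, where $b\in\Z_\pi$.
We call $b$ the \emph{label} of these two coordinates, and define
$$
\theta_\pi(v)=\sum_{b\in\Z_\pi}b\cdot(v_{b,1}+v_{b,2})\ \bmod\pi.
$$
The \emph{fiber} over $c\in\Z_\pi$ is the set of $v\in\01^{2\pi}$ with $\theta_\pi(v)=c$.

\begin{lemma}\label{lemfiber}
No nonzero function $g:\01^{2\pi}\rightarrow\F_2$ of degree at most $\pi/10$ vanishes on a whole fiber.
\end{lemma}

\begin{proof}
Suppose $g\neq 0$ has degree exactly $k\leq\pi/10$ and vanishes on the fiber over $c$.
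Fix a degree-$k$ monomial of $g$, say on coordinates $\ell_1,\ldots,\ell_k$ with labels $a_1,\ldots,a_k$.
For $j=1,\ldots,k$ in turn, choose labels $b_j,b'_j$ with
$$
2(b_j+b'_j)=a_j\pmod\pi,
$$
such that the $2k$ chosen labels differ from each other and from all of $a_1,\ldots,a_k$.
This is possible because $b_j$ determines $b'_j$. Each of the at most $3k$ labels in use excludes two values of $b_j$,
the requirement $b_j\neq b'_j$ excludes one more, and $6k+1<\pi$.

Writing $e$ for unit vectors, consider for each $j$ the three integer vectors
\begin{equation}\label{eqmoves}
e_{\ell_j}-e_{b_j,1}-e_{b_j,2}-e_{b'_j,1}-e_{b'_j,2},\qquad e_{b_j,1}-e_{b_j,2},\qquad e_{b'_j,1}-e_{b'_j,2}.
\end{equation}
The form $\theta_\pi$ vanishes on each of them, and their sum is $e_{\ell_j}$ modulo 2.

For each $j$, let $y_j$ be any one of these three vectors. Then $y_1,\ldots,y_k$ have disjoint supports.
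Let $v\in\01^{2\pi}$ be 1 exactly where some $y_j$ is $-1$.
Since $6k<\pi$, there are labels $b,b'$ outside the at most $3k$ labels in use such that $b+b'=c-\theta_\pi(v)$.
Change $v_{b,1}$ and $v_{b',2}$ to 1.
Now for every $I\subseteq[k]$, the vector $v+\sum_{j\in I}y_j$ is a 0/1-vector in the fiber over $c$. Hence
$$
\sum_{I\subseteq[k]}g\Big(v+\sum_{j\in I}y_j\Big)=0.
$$
The left side is the $k$-fold derivative of $g$ in the directions $y_1,\ldots,y_k$ (mod 2).
Because $g$ has degree $k$, this derivative does not depend on $v$ and is $\F_2$-linear in each direction.
Summing over all $3^k$ choices from~(\ref{eqmoves}), we find that the derivative in the directions $e_{\ell_1},\ldots,e_{\ell_k}$ is 0.
But that derivative is the coefficient of our monomial, which is 1.
\end{proof}

\begin{lemma}\label{lemset}
There is a set $E_\pi\subseteq\01^{2\pi}$ of odd size such that for all distinct $c,c'\in\Z_\pi$, the function
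$v\mapsto[v\in E_\pi]\cdot[\theta_\pi(v)\in\{c,c'\}]$ has degree at most $2\pi-\pi/10$.
\end{lemma}

\begin{proof}
Let $k=\floor{\pi/10}$. By Lemma~\ref{lemfiber}, the evaluations at the points of one fiber span all linear functionals on the
functions of degree at most $k$. So the fiber over $c$ has a subset $E^{(c)}$ such that $\sum_{v\in E^{(c)}}g(v)=g(0)$ for all such functions $g$.
Taking $g=1$ shows that $|E^{(c)}|$ is odd. Since $\pi$ is odd, the disjoint union $E_\pi=\bigcup_cE^{(c)}$ has odd size.
The function in the statement is the indicator of $E^{(c)}\cup E^{(c')}$, which is orthogonal to every $g$ of degree at most $k$.
By the duality of Reed-Muller codes~\cite[Chapter~13]{ms}, its degree is at most $2\pi-k-1$.
\end{proof}

\paragraph{Selector functions.}
Fix the parameters
$$
t_0=\ceil{160\ln m},\qquad L=m^{2t_0+3},\qquad\lambda=\ceil{4\ln L}=O(\log^2m).
$$
Let $\Pi$ be the set of primes in $(\lambda,2\lambda]$, let $W$ be their product, and let $\sigma=\sum_{\pi\in\Pi}2\pi$.
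Then $\log W=O(\log^3m)$ and $\sigma\leq 4\lambda|\Pi|=O(\log^4m)$.
By the prime number theorem, $|\Pi|\geq\lambda/(2\ln\lambda)$.
An integer between 1 and $L$ has at most $\ln L/\ln\lambda\leq|\Pi|/2$ divisors in $\Pi$.

For each $S\subseteq[m]$ we define a function $\Phi_S:\01^m\times\Z_W^m\rightarrow\F_2$.
Split $S$ into $\floor{|S|/\sigma}$ groups of size $\sigma$ and a remainder $S_0$.
Split each group into blocks, one of size $2\pi$ for each $\pi\in\Pi$, and label the coordinates of each block as above.
Writing $\pi(B)$ for the prime of block $B$, put
$$
\Phi_S(u,Y)=u_{S_0}\prod_{{\rm blocks}\ B}\big[u|_B\in E_{\pi(B)}\big]\cdot\big[\theta_{\pi(B)}(Y|_B)\in\{0,1\}\big].
$$
This is well defined because each $\pi\in\Pi$ divides $W$.

\begin{lemma}\label{lemselect}
\begin{enumerate}
\item[(a)] For every $d$, the functions $\Phi_S(\cdot,0)$ with $|S|\leq d$ form a basis of $P_d$.
\item[(b)] For every $V\in\Z_W^m$ and every integer $1\leq\Delta\leq L$, the function $u\mapsto\Phi_S(u,V+\Delta u)$
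has degree at most $\max(\sigma,\frac{159}{160}|S|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The indicator of a set of odd size has full degree. Hence $\Phi_S(u,0)$ equals $u_S$ plus monomials on proper subsets of $S$.

(b) The function depends only on the variables in $S$, so we may assume $|S|\geq\sigma$.
Consider a block $B$ whose prime $\pi$ does not divide $\Delta$.
The condition $\theta_\pi(V|_B)+\Delta\theta_\pi(u|_B)\in\{0,1\}$ says that $\theta_\pi(u|_B)$ is one of two distinct residues.
By Lemma~\ref{lemset}, the factor of this block has degree at most $|B|-\lambda/10$.
At least half of the blocks in each group are of this kind, so each group loses at least $\lambda|\Pi|/20\geq\sigma/80$ in degree.
The groups cover at least half of $S$, so the total loss is at least $|S|/160$.
\end{proof}

\paragraph{Definition of one stage.}
A stage starts from a family of polynomials $G_\gamma\in P_d$ indexed by \emph{states} $\gamma\in\01^H$, where $H'=H+m^2\leq L$.
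The decoder holds a point $u\in\01^m$ and a state $\gamma$, and wants to learn $G_\gamma(u)$.
The address it probes may contain $u$, but should reveal almost nothing about $\gamma$.

The decoder appends $m^2$ uniform bits $\kappa$ to the state, obtaining $\gamma'=(\gamma,\kappa)\in\01^{H'}$.
It also picks uniform masks $\beta_1,\ldots,\beta_{H'}\in\Z_W^m$, and computes $w=(w_0,\ldots,w_{H'})$ by
$$
w_k=\beta_k+(1-2\gamma'_k)u\mbox{ \ \ for }1\leq k\leq H',\qquad w_0=-\sum_{k=1}^{H'}\gamma'_kw_k.
$$
For $z\in\01^{H'}$, let $G_z$ be the polynomial indexed by the first $H$ bits of $z$.
By Lemma~\ref{lemselect}(a) there are unique coefficients $g_S(z)$ with $G_z=\sum_{|S|\leq d}g_S(z)\Phi_S(\cdot,0)$.
The table of this stage is
$$
\Tab(u,w)=\sum_{z\in\01^{H'}}\ \sum_{|S|\leq d}g_S(z)\,\Phi_S\Big(u,\ w_0+\sum_{k=1}^{H'}z_kw_k\Big).
$$
It depends linearly on the family $G$, and does not depend on the decoder's state.

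\paragraph{Analysis of one stage.}
Since $(z_k-\gamma'_k)(1-2\gamma'_k)=[z_k\neq\gamma'_k]$, the decoder's $w$ satisfies
$$
w_0+\sum_kz_kw_k=V_z+\Delta(z,\gamma')u,\mbox{ \ \ where }V_z=\sum_k(z_k-\gamma'_k)\beta_k.
$$
For $z=\gamma'$ this vector is 0, so that $z$ contributes exactly $G_\gamma(u)$ to the table entry. Therefore
\begin{equation}\label{eqstage}
G_\gamma(u)=\Tab(u,w)+G'_{\gamma',\beta}(u),
\end{equation}
where
$$
G'_{\gamma',\beta}(u)=\sum_{z\neq\gamma'}\ \sum_{|S|\leq d}g_S(z)\,\Phi_S(u,V_z+\Delta(z,\gamma')u).
$$
Neither $g_S(z)$ nor $V_z$ depends on $u$, and $1\leq\Delta(z,\gamma')\leq L$.
By Lemma~\ref{lemselect}(b), each $G'_{\gamma',\beta}$ has degree at most $\max(\sigma,\frac{159}{160}d)$.
We take $(\gamma',\beta)$, written in binary, as the next state, and $G'$ as the next family.
For bit strings that encode no pair $(\gamma',\beta)$, we let the polynomial be 0.
The new family depends linearly on the old one, and its states have $H'(1+m\ceil{\log W})$ bits.

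To see that $w$ is nearly uniform, we use the leftover hash lemma~\cite{ill}.
It says that if a random function $h:A\rightarrow B$ has $\Pr[h(\kappa)=h(\kappa')]\leq 1/|B|$ for all $\kappa\neq\kappa'$,
then for an independent uniform $\kappa\in A$, the pair $(h,h(\kappa))$ is within $\frac12\sqrt{|B|/|A|}$ of $h$ paired with an
independent uniform element of $B$.

Fix $u$ and $\gamma$. For every $\kappa$ the tuple $(w_1,\ldots,w_{H'})$ is uniform, so it is independent of $\kappa$.
It describes a function $h:\kappa\mapsto w_0$. If $\kappa\neq\kappa'$, then some $w_k$ has coefficient $\pm1$ in $h(\kappa)-h(\kappa')$,
so this difference is uniform in $\Z_W^m$. Hence the distance of $w$ from uniform is at most
\begin{equation}\label{eqbias}
{\textstyle\frac12}\sqrt{W^m/2^{m^2}}\leq 2^{-m^2/4}.
\end{equation}

\paragraph{Many stages in one probe.}
Let $f\in P_d$ and $1\leq t\leq t_0$. On query $i$, the decoder picks a uniform $a\in\01^m$ and sets $u=i\oplus a$.
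We start with state $a$ and the family $G_a(u)=f(u\oplus a)$, and run $t$ stages, all with the same $u$.
By induction, the state after $j$ stages has at most $m^{2j+2}$ bits.
Indeed, stage $j$ has $H'\leq 2m^{2j}\leq L$, and $2(1+m\ceil{\log W})\leq m^2$ for large $m$.

Let $\rho$ consist of $a$ and the $\kappa$ and $\beta$ of every stage, so that $\rho$ is the final state.
The address is $\tau=(u,w^{(1)},\ldots,w^{(t)})$, where $w^{(j)}$ comes from stage $j$.
The entry at this address is the sum, over the stages $j$, of that stage's table at $(u,w^{(j)})$.
Put $f_\rho(i)=G^{(t)}_\rho(i\oplus a)$, where $G^{(t)}$ is the final family.
Adding up~(\ref{eqstage}) over the stages gives the identity required by Definition~\ref{defred}.

For fixed $i$, the string $u$ is uniform. Bound~(\ref{eqbias}) holds for $w^{(j)}$ conditioned on all earlier randomness,
and hence also conditioned on $u,w^{(1)},\ldots,w^{(j-1)}$. So $\tau$ is within $t2^{-m^2/4}$ of uniform.
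We have proved:

\begin{lemma}\label{lemhigh}
For every $d$ and every $1\leq t\leq t_0$, there is a 1-probe reduction from degree $d$ to degree
$\max(\sigma,(\frac{159}{160})^td)$, of size $m^{O(t)}$ and bias $t2^{-m^2/4}$.
\end{lemma}

\subsection{Low degree: 2 probes}\label{seclow}

Lemma~\ref{lemhigh} stops working at degree $\sigma$. Finishing with a Hadamard code would cost $\log N=m^{O(\sigma)}$, which is too much.
Our second reduction works at every degree. It gains only a factor $K$ at size $m^{O(K)}$, but that is enough because $\sigma$ is small.

Fix integers $d\geq 0$ and $K\geq 2$, and let $b=4K+1$. We prove the next lemma in Appendix~\ref{applist}.

\begin{lemma}\label{lemlist}
Let $S,T\subseteq[m]$ have size at most $d$. There are affine maps $h_\ell:\F_2^m\rightarrow\F_2^b$, for $\ell\in S$, with the following property.
For every $e=(e_\ell)_{\ell\in S}\in(\F_2^b)^S$ there is a $\psi_e\in P_{2K}$ such that $\psi_e(a)=a_T$
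whenever $h_\ell(a)=e_\ell$ for more than $d/K$ indices $\ell\in S$.
\end{lemma}

\paragraph{Definition of the address.}
On query $i$, the decoder again picks a uniform $a\in\01^m$ and sets $u=i\oplus a$.
For every $\ell\in[m]$ and every nonempty $I\subseteq[m]$ of size at most $b$, it picks a uniform bit $\beta_{\ell,I}$ and sets
$$
w_{\ell,I}=\beta_{\ell,I}+u_\ell a_I.
$$
The pair $\tau=(u,w)$ is exactly uniform. For convenience, let $\beta_{\ell,\emptyset}=0$ and $w_{\ell,\emptyset}=u_\ell$.
For $g\in P_b$ with coefficients $g_I$, write $w_\ell(g)=\sum_Ig_Iw_{\ell,I}$ and $\beta_\ell(g)=\sum_Ig_I\beta_{\ell,I}$.
Then $w_\ell(g)$ can be computed from $\tau$, and
\begin{equation}\label{eqshare}
w_\ell(g)=\beta_\ell(g)+u_\ell\,g(a),\qquad w_\ell(1)=u_\ell.
\end{equation}

\paragraph{Analysis.}
For $f\in P_d$, expand $f(u\oplus a)=\sum_{|S|,|T|\leq d}c_{S,T}\,u_Sa_T$. The coefficients $c_{S,T}$ are linear in $f$.
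Consider one term $u_Sa_T$, and take the maps $h_\ell$ from Lemma~\ref{lemlist}.
For each $\ell\in S$, the indicators $[h_\ell=e_\ell]$ have degree at most $b$, and their sum over $e_\ell\in\F_2^b$ is 1.
Hence the bits
$$
y_e=\prod_{\ell\in S}w_\ell([h_\ell=e_\ell])
$$
can be computed from $\tau$ and satisfy $\sum_ey_e=u_S$. This lets us split
$$
u_Sa_T=\sum_ey_e\,\psi_e(a)\ +\ \sum_ey_e\,(a_T+\psi_e(a)).
$$
The first sum is the value at $a$ of a polynomial in $P_{2K}$ that is determined by $\tau$.
For the second sum, fix $a$ and $\beta$ and let $u$ vary.
By~(\ref{eqshare}), the $\ell$th factor of $y_e$ is a constant if $h_\ell(a)\neq e_\ell$, and has degree 1 otherwise.
If more than $d/K$ factors are non-constant, then $a_T+\psi_e(a)=0$ by Lemma~\ref{lemlist}.
So the second sum has degree at most $d/K$ in $u$, and hence also in $i$.

Summing over $S$ and $T$ with the coefficients $c_{S,T}$, we obtain
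$$
f(i)=A_\tau(a)+f_{a,\beta}(i),
$$
where $A_\tau\in P_{2K}$ and $f_{a,\beta}\in P_{\floor{d/K}}$ both depend linearly on $f$.
It remains to read $A_\tau(a)$, for which we use the Hadamard code.
We store two copies of the table with entries $\xi(A_\tau)$, indexed by $\tau$ and a linear functional $\xi$ on $P_{2K}$.
The decoder picks a uniform $\xi$. It probes $(\tau,\xi)$ in one copy and $(\tau,\xi+\mathrm{ev}_a)$ in the other,
where $\mathrm{ev}_a$ is evaluation at $a$. Both addresses are uniform, and the two entries sum to $A_\tau(a)$.
Taking $\rho=(a,\beta,\xi)$, we have proved:

\begin{lemma}\label{lemlow}
For all integers $d\geq 0$ and $K\geq 2$, there is a 2-probe reduction from degree $d$ to degree $\floor{d/K}$, of size $m^{O(K)}$ and bias 0.
\end{lemma}

\subsection{Proof of Theorem~\ref{thmain}}

We may assume $p\leq\log m$, since for larger $p$ we can use the code for $\floor{\log m}$ probes. Let
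$$
J=\floor{(p-1)/3}\geq 4,\qquad t=\ceil{160\ln(m)/J}\leq t_0,\qquad K=\floor{\sigma^{1/J}}+1.
$$
First apply Lemma~\ref{lemhigh} $J$ times. Since $(\frac{159}{160})^{tJ}m\leq 1$, this brings the degree down to at most $\sigma$.
Then apply Lemma~\ref{lemlow} $J$ times. Since $K^J>\sigma$, this brings it down to 0.
Lemma~\ref{lemchain} now gives a linear code with $3J+1\leq p$ probes and total bias $Jt2^{-m^2/4}\leq 1/n^2$.
Its length satisfies $\log N\leq m^{O(t+K)}$.

Clearly $t=O(1+\log(m)/p)$. The same bound holds for $K$, because $\sigma=O(\log^4m)$:
\begin{itemize}
\item If $4\leq J<8$, then $K=O(\log m)$ and $p\leq 24$.
\item If $J\geq 8$ and $p\leq\sqrt{\log m}$, then $K=O(\sqrt{\log m})=O(\log(m)/p)$.
\item If $p>\sqrt{\log m}$, then $K=O(1)$.
\end{itemize}
Hence $\log N\leq m^{O(1+\log(m)/p)}$. As $m=\ceil{\log n}$, this proves the theorem.

\section{Other data structure problems}\label{secapps}

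Theorem~\ref{thmain} can be placed on top of any data structure. Suppose a noiseless structure has length $n$,
makes $k$ probes, and has error probability $\eps$. Encode it with our code and simulate each of its probes.
By the union bound, the result is a $(kp,\delta,\eps+k(p\delta+1/n^2))$-error-correcting data structure.
For the two problems from the introduction one can do better than this.

\subsection{{\sc Membership}}

De Wolf~\cite[Theorem~2]{wolf} turns any $(p,100\delta,1/100)$-LDC of length $\ell$ for $1000s$ bits into a
$(p,\delta,49/100)$-error-correcting data structure of length $O(\ell\log n)$ for {\sc Membership}.
Our code meets this hypothesis when $100p\delta\leq 1/200$, which gives:

\begin{theorem}
For all $p\geq 13$, $\delta\leq 1/(20000p)$, and sufficiently large $s$, there is a $(p,\delta,49/100)$-error-correcting data structure
for $s$-out-of-$n$ {\sc Membership} of length $\exp((\log s)^{O(1+(\log\log s)/p)})\log n$.
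\end{theorem}

\subsection{{\sc Inner product}}

Because our decoder computes a parity, the number of probes need not grow with $r$.

\begin{theorem}
For all $p\geq 13$, sufficiently large $n$, and $1\leq r\leq n$, there is a $(p,\delta,p\delta+1/n)$-error-correcting data structure
for $\IP_{n,r}$ of length $\exp(r(\log n)^{O(1+(\log\log n)/p)})$.
\end{theorem}

\begin{proof}
Append a 0 to $x$ and encode the result as in Theorem~\ref{thmain}.
By Lemma~\ref{lemchain}, the codeword consists of at most $p$ tables $\Tab_j$, all of the same length $\ell$.
Replace $\Tab_j$ by the table indexed by $[\ell]^r$ whose entry at $(\tau_1,\ldots,\tau_r)$ is $\sum_k\Tab_j(\tau_k)$.
The total length is at most $p\ell^r$.

On query $y$, list the positions of its 1-bits, and pad the list to length $r$ with the position of the appended 0.
Generate probes for these $r$ positions independently. In each new table, probe the tuple of the $r$ corresponding addresses.
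Without noise, the parity of the probed bits is $x\cdot y$ mod 2.
The distances of the new probes from uniform sum to at most $r/n^2\leq 1/n$, so the error bound follows as in Lemma~\ref{lemchain}.
\end{proof}

\section{Future work}

\begin{itemize}
\item Can a constant number of probes achieve quasipolynomial or even polynomial length?
The obstacle in our construction is that each stage within one probe multiplies the length of the state by more than $m$.
Keeping the state of length $m^{O(1)}$ over $\log m$ stages would be a major step.
\item Can the bound of Theorem~\ref{thmain} be reached by linear codes with $3\leq p\leq 12$?
For $p=3$ this is asked in~\cite{bpp}.
\item For growing $p$, can the same tradeoff be obtained at a noise rate that does not depend on $p$?
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lemlist}}\label{applist}

If $d=0$ then $S$ is empty and the condition is vacuous, so assume $d\geq 1$.
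Our maps will depend only on the coordinates in $T$.
Choose independent uniformly random affine maps $h_\ell:\F_2^T\rightarrow\F_2^b$. For each $e$, define the list
$$
\Lambda_e=\{z\in\F_2^T : h_\ell(z)=e_\ell\mbox{ for more than $d/K$ indices }\ell\in S\}.
$$
We claim that with positive probability, no list contains $2K$ affinely independent points.

Fix affinely independent $z_1,\ldots,z_{2K}\in\F_2^T$, and sets $I_1,\ldots,I_{2K}\subseteq S$ that each have more than $d/K$ elements.
The values $h_\ell(z_j)$ are independent and uniform.
Suppose some $e$ satisfies $h_\ell(z_j)=e_\ell$ for all $j$ and all $\ell\in I_j$.
Then for each $\ell$, the values $h_\ell(z_j)$ with $\ell\in I_j$ all coincide.
This amounts to at least $\sum_j|I_j|-|S|\geq d$ independent coincidences, so it has probability at most $2^{-bd}$.
There are at most $2^{2Kd}$ choices for the points and at most $2^{2Kd}$ choices for the sets.
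Since $b=4K+1$, the union bound gives total probability at most $2^{-d}<1$, which proves the claim.

Fix maps as in the claim, and consider any $e$. If $\Lambda_e$ does not contain the all-1 vector, then $z_T=0$ on $\Lambda_e$ and we take $\psi_e=0$.
Otherwise, note that the affine hull of $\Lambda_e$ has dimension less than $2K$.
So there is a set $T'\subseteq T$ of fewer than $2K$ coordinates whose values determine a point of this hull.
The all-1 vector is then the only point of $\Lambda_e$ that is 1 on all of $T'$.
Hence $z_{T'}=z_T$ on $\Lambda_e$, and we take $\psi_e(a)=a_{T'}$.

\end{document}
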